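\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\makeatletter\let\c@equation\c@theorem\makeatother
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}\newcommand{\fz}{\mathfrak z}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
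\newcommand{\Rep}{\operatorname{Rep}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ev}{\mathsf{ev}}\newcommand{\coev}{\mathsf{coev}}
\newcommand{\KZ}{\mathrm{KZ}}\newcommand{\one}{\mathbf 1}\newcommand{\ot}{\otimes}

\title{A Kazhdan--Lusztig equivalence for quantum symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An involution of a complex simple Lie algebra gives rise to two braided module categories. One is defined by the cyclotomic Knizhnik--Zamolodchikov equations. The other is defined by Letzter's coideal subalgebra and its universal $K$-matrix. De Commer, Neshveyev, Tuset and Yamashita conjectured that the two are equivalent for $0<q<1$, and proved this in rank one and over formal power series.

We prove the equivalence for every symmetric pair and every $q$ that is not a root of unity. For real $q$ it is unitary, and it holds along the whole real one-parameter family that exists in the Hermitian case. This yields a Kohno--Drinfeld theorem of type $B$ at numerical values of $q$.

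The proof realizes both categories as the same quotient of a reflective algebra. On the way, we show that $K$-matrices generate all intertwiners for the coideal subalgebra, in every type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex simple Lie algebra $\fg$ produces braid group representations in two ways: by the monodromy of the Knizhnik--Zamolodchikov (KZ) equations, and by the $R$-matrix of $U_q(\fg)$. Kohno \cite{Koh} and Drinfeld \cite{Dri} showed that these agree over formal power series. Kazhdan and Lusztig \cite{KL} proved that the underlying braided categories are equivalent at numerical values of the parameter; see also \cite{NT1}.

Both constructions have a version with boundary. It is attached to an involution $\theta$ of $\fg$ with fixed subalgebra $\fk$, and it produces representations of the braid groups of type $B$.
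\begin{enumerate}
\item Enriquez \cite{Enr} showed that the cyclotomic KZ equations make the representations of $\fk$ into a braided module category.
\item Letzter \cite{Let1} quantized $U(\fk)$ as a coideal subalgebra $B\subset U_q(\fg)$. Balagovi\'c and Kolb \cite{BK}, following Bao and Wang \cite{BW}, constructed its universal $K$-matrix. Kolb \cite{Kol2} proved that $B$-modules form a braided module category.
\end{enumerate}
De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY1} conjectured that for $0<q<1$ these are equivalent as braided module C$^*$-categories, and confirmed this in rank one. They later proved the formal analogue \cite{DNTY2}. That proof uses cohomological induction and gives no control of convergence. Brochier \cite{Bro1} had earlier proved a formal theorem for automorphisms that fix only a Cartan subalgebra. For a different connection attached to symmetric pairs, see \cite{BM}. This leaves two questions:
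\begin{enumerate}
\item[(Q1)] Are the categories in (1) and (2) equivalent at numerical values of $q$?
\item[(Q2)] Does the $K$-matrix, together with $U_q(\fg)$-linear maps, generate the category in (2)?
\end{enumerate}
We answer both affirmatively. The first answer completes the following table.

\begin{center}\small
\begin{tabular}{lll}
\hline
 & Without boundary & With boundary\\
\hline
Analytic side & KZ equations & cyclotomic KZ equations\\
Algebraic side & $U_q(\fg)$, $R$-matrix & $B\subset U_q(\fg)$, $K$-matrix\\
Formal comparison & \cite{Koh,Dri} & \cite{DNTY2}\\
Numerical comparison & \cite{KL} & Theorem A\\
\hline
\end{tabular}
\end{center}

Write $q=e^{-h}$. If $\fk$ has a center, then both constructions depend on a character $\chi$ of $\fk$; otherwise $\chi=0$. Call $(h,\chi)$ \emph{admissible} if either
\begin{itemize}
\item $\chi=0$ and $h\in\C\setminus\pi i\Q$, or
\item $\chi$ is a real character and $h\in\R\setminus\{0\}$.
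\end{itemize}
Let $\cM^{\KZ}_{h,\chi}$ be the category in (1) generated by the one-dimensional module $\C_\chi$. Let $\cM^B_{h,\chi}$ be the category in (2) generated by the character $\zeta_\chi$ of $B$ that deforms $\chi$. Both are defined in Section~\ref{sec:two}.

\medskip
\noindent\textbf{Theorem A} (Theorem~\ref{thm:main})\textbf{.} \emph{For every symmetric pair with $\fg$ simple and every admissible $(h,\chi)$, there is an equivalence of braided module categories
\[
\cM^{\KZ}_{h,\chi}\;\simeq\;\cM^B_{h,\chi},\qquad \C_\chi\mapsto\zeta_\chi,
\]
over the Kazhdan--Lusztig equivalence. It is unitary when $h$ is real.}

\medskip
\noindent\textbf{Corollary B} (Corollary~\ref{cor:KD})\textbf{.} \emph{For admissible $(h,\chi)$, the type $B$ braid group representations given by the cyclotomic KZ equations agree, on every multiplicity space, with those given by the $R$-matrix and the $K$-matrix.}

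\medskip
\noindent\textbf{Theorem C} (Corollary~\ref{cor:gen})\textbf{.} \emph{For admissible $(h,\chi)$, every $B$-linear map $\zeta_\chi\ot V\to\zeta_\chi\ot W$ is a linear combination of composites of $K$-matrices and $U_q(\fg)$-linear maps.}

\medskip
Equivalently, a twisted reflection equation algebra maps onto the quantum symmetric space. For real $q$ and the standard coideal, De Commer and Matassa \cite{DM} obtained this apart from certain exceptional cases.

Our tool is the reflective algebra. Laugwitz, Walton and Yakimov \cite{LWY} showed that it is initial among quasitriangular comodule algebras. In the same way it maps to the algebra of any pointed braided module category, by the moment map of Ben-Zvi, Brochier and Jordan \cite{BBJ}. On invariants this map is a character, which we call the \emph{central character}; cf.\ \cite{KS}.

\medskip
\noindent\textbf{Theorem D} (Theorem~\ref{thm:crit})\textbf{.} \emph{Suppose that a pointed braided module category is nondegenerate and is generated by its $K$-matrices. Then any other one with the same central character, and with morphism spaces of the same dimensions, is equivalent to it.}

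\medskip
The idea of recovering a category from a trace goes back to Jones and Wenzl; cf.\ \cite{KW}. Here it reduces Theorem A to the equality of countably many analytic functions of $h$. We prove that equality near $h=0$ with Luna's slice theorem, without using the formal equivalence of \cite{DNTY2}.

The conjecture in \cite{DNTY1} also involves a third module category, built from Vogan diagrams. We do not treat it, and we do not treat roots of unity.

\section{Preliminaries on braided module categories}\label{sec:prelim}

This section fixes terminology and recalls how a module category is recovered from an algebra. Categories are $\C$-linear, have finite-dimensional morphism spaces, and are closed under direct sums and summands. We suppress associators.

Let $\cC$ be a semisimple rigid monoidal category with simple unit $\one$ and braiding $c$. Duals are written $V^\vee$, with $\ev_V\colon V^\vee\ot V\to\one$ and $\coev_V\colon\one\to V\ot V^\vee$. Let $V\mapsto V^\sigma$ be a strict braided involution of $\cC$.

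\begin{definition}[\cite{Bro2,Kol2,DNTY1}]
A \emph{$\sigma$-braiding} on a right $\cC$-module category $\cM$ is a natural isomorphism $e_{Y,V}\colon Y\ot V\to Y\ot V^\sigma$ such that
\begin{align}
e_{Y\ot V,W}&=(1_Y\ot c_{W^\sigma,V})(e_{Y,W}\ot 1_V)(1_Y\ot c_{V,W}),\label{eq:e1}\\
e_{Y,V\ot W}&=(e_{Y,V}\ot 1_{W^\sigma})\,e_{Y\ot V,W}.\label{eq:e2}
\end{align}
We call $(\cM,Y,e)$ a \emph{pointed braided module category} if $\End(Y)=\C$ and every object of $\cM$ is a summand of some $Y\ot V$.
\end{definition}

For $\sigma=\mathrm{id}$, these are the braidings of \cite{LWY} up to a ribbon twist and a change of sides.

\smallskip
\textbf{Change of base.} Let $F\colon\cC\to\cC'$ be a braided equivalence and $u_V\colon F(V^\sigma)\to F(V)^\sigma$ a monoidal natural isomorphism. Then $(F,u)$ transports pointed braided module categories from $\cC$ to $\cC'$. An equivalence \emph{over} $(F,u)$ is an equivalence after this transport.

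\smallskip
\textbf{The algebra of a pointed category.} For $X\in\cC$, put $A(X):=\Hom_\cM(Y,Y\ot X)$. This is a functor of $X$, with $A(\one)=\C$ and with products
\[
A(X)\times A(X')\to A(X\ot X'),\qquad a\cdot b:=(a\ot1_{X'})\,b.
\]
For $b\in A(X^\vee)$ and $a\in A(X)$, put $\langle b,a\rangle:=A(\ev_X)(b\cdot a)\in\C$. Under $A(X^\vee)\cong\Hom(Y\ot X,Y)$, this pairing is composition. We call $\cM$ \emph{nondegenerate} if all these pairings are nondegenerate. A module C$^*$-category is nondegenerate, since $a^*a>0$ for $a\neq0$. The braiding is recorded by the elements
\[
k_V:=(e_{Y,V}\ot1_{V^\vee})(1_Y\ot\coev_V)\in A(V^\sigma\ot V^\vee).
\]

\begin{lemma}\label{lem:recon}
Let $(\cM,Y,e)$ and $(\cM',Y',e')$ be pointed braided module categories over $\cC$. Let $f\colon A\to A'$ be a multiplicative natural isomorphism with $f(k_V)=k'_V$ for all $V$. Then $f$ extends to an equivalence of braided module categories sending $Y\ot V$ to $Y'\ot V$.
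\end{lemma}

\begin{proof}
We have $\Hom(Y\ot V,Y\ot W)\cong A(W\ot V^\vee)$. Composition and the action of $\cC$ are expressed through the product of $A$ and morphisms of $\cC$. So $f$ defines a fully faithful module functor on the objects $Y\ot V$, and it extends to their summands. It sends $e_{Y,V}$ to $e'_{Y',V}$. By \eqref{eq:e1} and naturality, these morphisms determine the braidings.
\end{proof}

\section{Reflective algebras and central characters}\label{sec:refl}

We now prove Theorem D. Retain the notation of Section~\ref{sec:prelim}.

\subsection{The moment map}
Define
\[
\cL(X):=\int^{V}\Hom_\cC(V^\sigma\ot V^\vee,X)=\bigoplus_{V\text{ simple}}\Hom_\cC(V^\sigma\ot V^\vee,X),
\]
and write $[V,f]$ for the class of $f\colon V^\sigma\ot V^\vee\to X$. Consider the isomorphism
\[
\beta:=(1_{W^\sigma}\ot c_{V^\vee,W^\vee})(c^{-1}_{W^\sigma,V^\vee}\ot1_{W^\vee})\colon V^\vee\ot W^\sigma\ot W^\vee\to W^\sigma\ot W^\vee\ot V^\vee,
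\]
and put $[V,f]\cdot[W,f']:=[V\ot W,\,(f\ot f')(1_{V^\sigma}\ot\beta^{-1})]$. We call $\cL$ the \emph{reflective algebra} of $(\cC,\sigma)$. It is a twisted, categorical form of the algebra $R_H(\Bbbk)$ of \cite{LWY}. As for $A$, put $\langle y,x\rangle:=\cL(\ev_X)(y\cdot x)\in\cL(\one)$.

\begin{definition}
The \emph{moment map} of $(\cM,Y,e)$ is the natural transformation
\[
\mu\colon\cL\to A,\qquad [V,f]\mapsto A(f)(k_V).
\]
The \emph{central character} is its component $\omega\colon\cL(\one)\to\C$.
\end{definition}

\begin{lemma}[cf.\ \cite{BBJ,DM,LWY}]\label{lem:mult}
The moment map is multiplicative.
\end{lemma}

\begin{proof}
Naturality of the braiding gives, for all $Z$,
\begin{align*}
(c_{Z,V}\ot1)(1_Z\ot\coev_V)&=(1_V\ot c_{Z,V^\vee}^{-1})(\coev_V\ot1_Z),\\
(c_{V,Z}^{-1}\ot1)(1_Z\ot\coev_V)&=(1_V\ot c_{V^\vee,Z})(\coev_V\ot1_Z).
\end{align*}
Expand $k_{V\ot W}$ by \eqref{eq:e2} and \eqref{eq:e1}, and apply the first identity to the crossing $c_{V,W}$. This gives $k_{V\ot W}=(e_{Y,V}\ot1)(1_Y\ot\rho)\,k_W$, where
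\[
\rho=(c_{W^\sigma,V}\ot1\ot1)(1\ot c_{V,W^\vee}^{-1}\ot1)(1_{W^\sigma\ot W^\vee}\ot\coev_V).
\]
The second identity for $Z=W^\vee$ and the first for $Z=W^\sigma$ give $\rho=(1_V\ot\beta)(\coev_V\ot1)$. Hence $k_{V\ot W}=A(1\ot\beta)(k_V\cdot k_W)$, which is the claim.
\end{proof}

\subsection{A comparison criterion}

\begin{theorem}\label{thm:crit}
Let $(\cM,Y,e)$ and $(\cM',Y',e')$ be pointed braided module categories over $\cC$. Suppose that $\cM'$ is nondegenerate, that $\mu'$ is surjective, that $\omega=\omega'$, and that $\dim A(X)=\dim A'(X)$ for all $X$.
\begin{enumerate}[\upshape(a)]
\item There is an equivalence of pointed braided module categories $E\colon\cM\to\cM'$.
\item Suppose also that $\cM$ and $\cM'$ are module C$^*$-categories. Assume that in each of them, for simple $V$, the adjoint of the braiding of the base object with $V^\sigma$ is its braiding with $V$, times a scalar of modulus one. Then $E$ is unitary.
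\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $N(X):=\{x\in\cL(X):\omega\langle y,x\rangle=0\text{ for all }y\in\cL(X^\vee)\}$. By Lemma~\ref{lem:mult},
\[
\omega\langle y,x\rangle=\langle\mu(y),\mu(x)\rangle=\langle\mu'(y),\mu'(x)\rangle.
\]
So $\ker\mu\subset N$. Since $\mu'$ is surjective and $\cM'$ is nondegenerate, $\ker\mu'=N$. Therefore
\[
\dim A'(X)=\dim\cL(X)/N(X)\le\dim\cL(X)/\ker\mu\le\dim A(X).
\]
Equality holds throughout, so $\mu$ is surjective with kernel $N$. Thus there is a multiplicative natural isomorphism $f$ with $f\mu=\mu'$. Since $k_V=\mu[V,\mathrm{id}]$, Lemma~\ref{lem:recon} applies.

(b) On the objects $Y\ot V$, define a second module functor by $E^\sharp(T):=E(T^*)^*$. Then $r:=(E^\sharp)^{-1}E$ induces a natural automorphism of $A$. It is positive: for $0\neq a\in A(X)$,
\[
a^*r(a)=E^\sharp(a^*)E(a)=E(a)^*E(a)>0.
\]
By hypothesis $r(k_V)=\epsilon_Vk_V$ with $|\epsilon_V|=1$ for simple $V$. Positivity forces $\epsilon_V=1$. Since $\mu$ is surjective, $r=\mathrm{id}$. Hence $E=E^\sharp$.
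\end{proof}

\section{Two module categories attached to a symmetric pair}\label{sec:two}

Here we state the results that we use from the literature.

\subsection{Standing notation}
\begin{itemize}
\item $\fg$ is a complex simple Lie algebra. $G$ is its simply connected group, with maximal torus $T$, center $Z(G)$ and compact form $U$.
\item $P\supset Q$ are the weight and root lattices, $\alpha_i$ ($i\in I$) are the simple roots, and $V_\lambda$ ($\lambda\in P^+$) are the simple modules.
\item The invariant form gives short roots square length $2$. Its Casimir tensor is $t$. For $\beta\in P$, the element $H_\beta$ acts on the weight $\nu$ by $(\beta,\nu)$.
\item $(I_\bullet,\tau)$ is the Satake diagram of an involution $\theta\neq1$. Put $\Theta:=-w_\bullet\tau$, where $w_\bullet$ is the longest element for $I_\bullet$. The root lattice of $I_\bullet$ is $Q_\bullet$.
\item $\sigma:=\tau\tau_0$, where $\tau_0=-w_0$. The automorphism $\tau_0$ commutes with $\Theta$.
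\item A node $i$ is \emph{split} if $\Theta\alpha_i=-\alpha_i$, that is, if $\tau i=i$ and $i$ is orthogonal to $I_\bullet$.
\item $\fg=\fk\oplus\fm$ is the decomposition for $\theta$. Accordingly $t=t^\fk+t^\fm$, and $C^\fk$ is the Casimir element of $t^\fk$. The group $K:=G^\theta$ is connected \cite{Ste}.
\item $\fz$ is the center of $\fk$. The pair is \emph{Hermitian} if $\fz\neq0$. In that case $\dim\fz=1$, $\theta$ is inner, and $\sigma=1$.
\item A character $\chi$ of $\fk$ is \emph{real} if it is real on $\sqrt{-1}\operatorname{Lie}(K\cap U)$. Put $\chi^\sharp:=(\chi\ot1)(t^\fk)\in\fz$. The characters of $K$ form a lattice in the space of real characters.
\item $\Gamma:=\{\lambda\in P^+:V_\lambda^K\neq0\}$.
\end{itemize}
By the Cartan--Helgason theorem \cite[Ch.~V]{Hel}, $\dim V_\lambda^K\le1$, and
\begin{equation}\label{eq:CH}
\Gamma=\{\lambda\in P^+:\Theta\lambda=-\lambda,\ \langle\lambda,\alpha_i^\vee\rangle\text{ is even for all split }i\}.
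\end{equation}
Moreover $\Gamma\subset(1-\Theta)P$, because a weight in $\Gamma$ is trivial on the kernel of $x\mapsto x\theta(x)^{-1}$ on $T$.

For $\chi=0$, a function of $h$ is called \emph{analytic} if it is meromorphic on $\C$ and regular at $0$ and at all admissible $h$. For $\chi\neq0$, it is called analytic if it is real-analytic on $\R$. In both cases the identity theorem applies.

\subsection{The Kazhdan--Lusztig equivalence}
Let $U_q(\fg)$ have generators $E_i,F_i,K_\beta$ ($\beta\in P$), with $K_i=K_{\alpha_i}$ and
\[
\Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad\Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i.
\]
Let $\cC_h$ be its category of finite-dimensional modules of type one, where $q^x:=e^{-hx}$. We use the braiding of \cite{BK}. It is the flip, followed by $q^{-(\mathrm{wt},\mathrm{wt})}$, followed by the quasi-$R$-matrix, which lowers weights in the first factor and raises them in the second. For real $h$, $\cC_h$ is a C$^*$-category and $c_{V,W}^*=c_{W,V}$. We realize each $V_\lambda$ on a fixed vector space, with matrices analytic in $h$.

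Let $\cD_h$ be the Drinfeld category. This is $\Rep G$ with the KZ associator at $\hbar:=h/\pi i$ and with braiding $\mathrm{flip}\circ e^{ht}$. At $h=0$, both categories are $\Rep G$. (Several of our sources use $-\hbar$ for our $\hbar$.)

\begin{theorem}[\cite{KL,NT1,NT2}]\label{thm:KL}
For $h\notin\pi i\Q$, there is a braided equivalence $F\colon\cD_h\to\cC_h$ with $F(V_\lambda)\cong V_\lambda$ for all $\lambda$. It is unique up to monoidal isomorphism. For real $h$ it can be chosen unitary.
\end{theorem}

The diagram automorphism $\sigma$ acts on both categories. If $\sigma\lambda=\lambda$, let $\iota\colon V_\lambda^\sigma\to V_\lambda$ be the isomorphism that fixes a highest weight vector. The elements
\[
c_\lambda:=[V_\lambda,\ \ev_{V_\lambda}\circ c_{V_\lambda,V_\lambda^\vee}\circ(\iota\ot1)],\qquad\sigma\lambda=\lambda,
\]
form a basis of $\cL(\one)$.

\begin{lemma}\label{lem:u}
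There is a monoidal isomorphism $u_V\colon F(V^\sigma)\to F(V)^\sigma$ with $\iota\circ u_{V_\lambda}=F(\iota)$ whenever $\sigma\lambda=\lambda$. It is unitary if $F$ is. The induced isomorphism of reflective algebras fixes every $c_\lambda$.
\end{lemma}

\begin{proof}
Some $u$ exists by the uniqueness in Theorem~\ref{thm:KL}. The monoidal automorphisms of $F$ form the finite group $Z(G)$. So $u$ can be changed by $Z(G)$, and $u^*u=1$ when $F$ is unitary.

For $\sigma\lambda=\lambda$, write $\iota u_{V_\lambda}=u_\lambda F(\iota)$ with $u_\lambda\in\C^\times$. For $\sigma$-fixed $\lambda,\lambda',\nu$, the involution $\sigma$ acts on $\Hom(V_\nu,V_\lambda\ot V_{\lambda'})$ in both categories. Since $u$ is monoidal, $F$ intertwines the two actions up to the scalar $(u_\nu/u_\lambda u_{\lambda'})^{\pm1}$. Taking $\nu=\lambda+\lambda'$ shows that $\lambda\mapsto u_\lambda$ extends to a character of $P^\sigma$.

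Next take $\lambda=\lambda'=2\rho$ and $\nu=2\lambda-\alpha$, where $\alpha$ is the sum of a $\sigma$-orbit of simple roots. The multiplicity space has dimension one, unless the orbit consists of two adjacent nodes. In that case it has dimension two, and the flip has trace zero on it. Indeed, none of the weights $\nu$, $\nu+\alpha_i$, $\nu+\alpha_{\sigma i}$ is twice a weight of $V_\lambda$, so $V_\nu$ has coefficient zero in $S^2V_\lambda-\Lambda^2V_\lambda$.

Thus the braiding splits the multiplicity space into eigenlines with distinct eigenvalues. On each line, $\sigma$ acts by a sign. By continuity in $h$, this is the classical sign in both categories. As $F$ is braided, $u_\nu=u_\lambda^2$.

So our character is trivial on $Q^\sigma=P^\sigma\cap Q$. It therefore extends to a character of $P/Q$, that is, to an element of $Z(G)$. Divide $u$ by this element. The last assertion follows from the definition of $c_\lambda$.
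\end{proof}

From now on we fix $(F,u)$ as in Lemma~\ref{lem:u}, and use it to identify $\cD_h$ with $\cC_h$.

\subsection{The coideal subalgebra}\label{sec:B}
Let $B\subset U_q(\fg)$ be generated by $E_j,F_j$ for $j\in I_\bullet$, by $K_\beta$ for $\Theta\beta=\beta$, and by
\[
B_i=F_i+\varsigma_i\,T_{w_\bullet}(E_{\tau i})K_i^{-1},\qquad i\notin I_\bullet.
\]
We take the standard parameters of \cite{DNTY1}. Each $\varsigma_i$ is a constant times a rational power of $q$, and $\varsigma_{\tau i}=\pm\varsigma_i$. We use the following facts.

\begin{enumerate}[(B1)]
\item \cite{Let1,Kol1,DNTY1} $B$ is a right coideal, and it is a $*$-subalgebra for real $h$. At $h=0$, its generators become generators of $\fk$, once $K_\beta$ is replaced by $(K_\beta-1)/(q-1)$. We have
\[
\Delta(B_i)=B_i\ot K_i^{-1}+1\ot F_i+(\text{terms whose second leg has positive weight}).
\]
For split $i$, $\Delta(B_i)=B_i\ot K_i^{-1}+1\ot B_i$.

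\item \cite{Koo} For split $i$, a scalar multiple $b_i$ of $B_i$ has the following property. Let $\zeta$ be a one-dimensional $B$-module on which $b_i$ acts by the $q_i$-number $[s]$. On $\zeta$ tensored with the simple $U_{q_i}(\mathfrak{sl}_2)$-module of dimension $n+1$, the eigenvalues of $b_i$ are $[s+m]$ for $m=n,n-2,\dots,-n$.

\item \cite{DNTY1,DNTY2} For real $h\neq0$ and a real character $\chi$ of $\fk$, there is a $*$-character $\zeta_\chi$ of $B$ with
\[
\zeta_\chi(K_\beta)=q^{\chi(H_\beta)},\qquad\zeta_\chi(b_i)=\big[\chi(b_i|_{h=0})\big]\quad(i\text{ split}),
\]
which vanishes on the other generators. For every $h$, we let $\zeta_0$ be the counit.

\item \cite{BK,Kol2,DNTY1} There are natural $B$-linear isomorphisms $\cK_V\colon V\to V^\sigma$. They have the form $\cK_V=\Upsilon S$, where $S$ maps the weight space $V_\nu$ bijectively onto $(V^\sigma)_{\Theta\nu}$, and $\Upsilon-1$ raises weights. The operators $c_{V^\sigma,V'}(\cK_V\ot1)c_{V',V}$ are given by elements $\mathbb K_V\in B\ot\End(V)$, and these define a $\sigma$-braiding on finite-dimensional $B$-modules. This holds over $\C(q^{1/N})$ for a suitable $N$, and by specialization for real $h\neq0$.

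\item \cite{DNTY2} At $h=0$, the $K$-matrix $\cK_V$ is regular. Its value is the action of an element $z\in G$ with $\sigma^{-1}\circ\Ad z=\theta$.
\end{enumerate}
The homogeneous components of $\Upsilon$ are determined recursively by their skew derivatives \cite{BK}. So $\cK_V$ has poles only at nontrivial roots of unity, and it is analytic. Since $\theta$ is an involution that preserves $U$, we have $z\in U$ and $\sigma(z)z\in Z(G)$.

\begin{definition}
The category $\cM^B_{h,\chi}$ consists of the direct summands of the $B$-modules $\zeta_\chi\ot V$ for $V\in\cC_h$. Its base object is $\zeta_\chi$. We write $\cK^\chi_V:=(\zeta_\chi\ot1)(\mathbb K_V)$, with $\cK^0_V=\cK_V$.
\end{definition}

Proposition~\ref{prop:an}(c) below shows that, for $\chi=0$, every morphism at an admissible $h$ extends to an analytic family. So the braiding remains natural at non-real $h$.

\subsection{The cyclotomic KZ category}
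Let $Y$ be a $\fk$-module and let $V,W$ be $\fg$-modules. On $Y\ot V\ot W$, with legs numbered $0,1,2$, consider the equation
\[
\frac{dH}{dw}=\hbar\left(\frac{t^\fk_{12}-t^\fm_{12}}{w+1}+\frac{t_{12}}{w-1}+\frac{2t^\fk_{01}+C^\fk_1}{w}\right)H.
\]
Let $\Psi$ be the operator comparing its normalized solutions at $w=0$ and $w=1$. Let $\cM^{\KZ}_{h,\chi}$ consist of the summands of the $\fk$-modules $\C_\chi\ot V$. For $\chi=0$ this is $\Rep K$.

By \cite{Enr,DNTY1}, the associator $\Psi$ and the operators
\begin{equation}\label{eq:eKZ}
e_{Y,V}=(1\ot z)\exp\!\big(h(2t^\fk_{01}+C^\fk_1)\big)
\end{equation}
make $\cM^{\KZ}_{h,\chi}$ a pointed braided module category over $\cD_h$. It is a module C$^*$-category for real $h$.

The equation is non-resonant for admissible parameters, so $\Psi$ is analytic. We have $\Psi=1$ at $h=0$. The Taylor coefficients of $\Psi$ are polynomial in $\chi$, and the coefficient of $h$ is a multiple of $t^\fk_{12}-t^\fm_{12}$. Here $A(X)=X^K$.

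\begin{example}\label{ex:classical}
Let $h=0$. Then $\cL(X)$ is the space of regular maps $x\colon G\to X$ with $x(\sigma(g)g'g^{-1})=g\,x(g')$, and the product is pointwise. For both families, $\mu$ is evaluation at $z$. The twisted conjugacy class of $z$ is closed and has stabilizer $K$ \cite{Ric}. Hence $\mu\colon\cL(X)\to X^K$ is surjective.
\end{example}

\section{Generation by the \texorpdfstring{$K$}{K}-matrix}\label{sec:gen}

In this section $A$ and $\mu$ refer to $\cM^B_{h,\chi}$. We view $A(X)$ as the space of vectors in $\zeta_\chi\ot X$ on which $B$ acts by $\zeta_\chi$. The product is then the tensor product of vectors. The weights of such a vector satisfy $\Theta\xi=-\xi$, by the action of the $K_\beta$.

\subsection{Spherical vectors}
The first lemma follows an argument of Letzter \cite{Let2}. We include it to cover all admissible parameters.

\begin{lemma}\label{lem:sph}
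Let $(h,\chi)$ be admissible and $0\neq a\in A(V_\lambda)$. Then $a$ has a nonzero component of weight $w_0\lambda$, and $\lambda\in\Gamma$. In particular, $\dim A(V_\lambda)\le\dim V_\lambda^K$.
\end{lemma}

\begin{proof}
Let $a_\xi\neq0$ be a weight component of minimal height. For $i\notin I_\bullet$, by (B1), the component of $(B_i-\zeta_\chi(B_i))a$ of weight $\xi-\alpha_i$ is $F_ia_\xi$. Hence $F_ia_\xi=0$. The same holds for $i\in I_\bullet$, because $F_ia=0$. So $\xi=w_0\lambda$, and therefore $\dim A(V_\lambda)\le1$.

Let $i$ be split. The weight spaces $\xi+\mathbb Z\alpha_i$ form a simple $U_{q_i}(\mathfrak{sl}_2)$-module of dimension $n+1$, where $n=-\langle\xi,\alpha_i^\vee\rangle$. The component of $a$ in this module is a nonzero eigenvector of $b_i$, with eigenvalue $\zeta_\chi(b_i)=[s]$. For admissible parameters, $[s+m]=[s]$ only if $m=0$. So $n$ is even by (B2). Now \eqref{eq:CH} gives $-\xi\in\Gamma$, and hence $\lambda\in\Gamma$.
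\end{proof}

Put $\deg\nu:=\hgt(\nu-\Theta\nu)$. This is nonnegative on $Q^+$, and it vanishes there exactly on $Q^+\cap Q_\bullet$. Also $\deg\Theta\nu=-\deg\nu$.

\begin{proposition}\label{prop:an}
Fix a real character $\chi$.
\begin{enumerate}[\upshape(a)]
\item The matrix $\cK_V^\chi$ is analytic and equals $z$ at $h=0$. Its Taylor coefficients at $0$ are polynomial in $\chi$.
\item For every $r$, $\cK_V^\chi$ maps the weight spaces of $V$ of degree $\le r$ into the weight spaces of $V^\sigma$ of degree $\ge-r$.
\item We have $\dim A(X)=\dim X^K$ for admissible $h$. These spaces vary analytically, with limit $X^K$ at $h=0$.
\item If $\chi$ is a character of $K$, then there is a module $V'$ that has $\zeta_\chi$ as a summand for all small real $h\neq0$. This summand is spanned by an analytic unit vector $v(h)$, and $v(0)$ spans a copy of $\C_\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
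\emph{The case $\chi=0$.} Parts (a) and (b) follow from (B4) and (B5). For (c), let $\lambda\in\Gamma$. By Example~\ref{ex:classical}, some $x\in\cL(V_\lambda)$ has $\mu(x)\neq0$ at $h=0$. Extending $x$ analytically shows that $A(V_\lambda)\neq0$ for small $h$. Now $A(V_\lambda)$ is the kernel of a matrix that is analytic in $h$, and this kernel is $V_\lambda^K$ at $h=0$. So it is nonzero for all $h$. Lemma~\ref{lem:sph} completes (c).

\smallskip
\emph{Part \textup{(d)}.} Choose $V'$ containing $\C_\chi$, and let $p$ be the projection onto such a line. By the case just treated, the $*$-algebras $\End_B(V')$ vary analytically, with limit $\End_K(V')$. Extend $p$ to a self-adjoint analytic section and take its spectral projection near $1$. This gives a line $\C v(h)$ that is a $B$-module.

On this line, $K_\beta$ acts by $q^{(\beta,\nu)}$ for a weight $\nu$ of $V'$. By (B2), each $b_i$ with $i$ split acts by $[m]$ for an integer $m$. By continuity, $(\beta,\nu)=\chi(H_\beta)$ and $m=\chi(b_i|_{h=0})$. Each remaining generator has nonzero weight for some $K_\beta\in B$, so it acts by zero. Thus the line is $\zeta_\chi$.

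\smallskip
\emph{General $\chi$.} Write $\chi=x\chi_1$, where $\chi_1$ generates the characters of $K$. After enlarging $N$, the entries of $\cK_V^\chi$ are Laurent polynomials in $q^{x/N}$ with coefficients in $\C(q^{1/N})$. So their Laurent coefficients at $h=0$ are polynomials in $x$. It therefore suffices to prove (a) at $h=0$, and (b), for integers $x$. In that case, by (d),
\begin{equation}\label{eq:compress}
\cK_V^\chi=(v(h)^*\ot1)\;c_{V^\sigma,V'}(\cK_V\ot1)c_{V',V}\;(v(h)\ot1).
\end{equation}
This is regular at $0$, with value $z$. The first braiding can only lower weights in $V$, and the second can only raise weights in $V^\sigma$. So (b) follows from the case $\chi=0$. Finally, (c) is proved as before.
\end{proof}

\subsection{Surjectivity of the moment map}

\begin{proposition}\label{prop:onto}
If $(h,\chi)$ is admissible and $\cM^B_{h,\chi}$ is nondegenerate, then $\mu$ is surjective.
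\end{proposition}

\begin{proof}
Let $\Gamma_0$ be the set of $\lambda\in\Gamma$ for which $\mu\colon\cL(V_\lambda)\to A(V_\lambda)$ is nonzero. We must show that $\Gamma_0=\Gamma$.

\smallskip
\emph{Step 1: $(1-\Theta)P^+\subset\Gamma_0$.} Let $V=V_\lambda$ with $\lambda\in P^+$, and let $r:=\deg\lambda$. This is the largest degree of a weight of $V$. The two filtrations in Proposition~\ref{prop:an}(b) have terms of equal dimension, by the map $S$ of (B4). As $\cK_V^\chi$ is invertible, its block from degree $r$ to degree $-r$ is nonzero.

Consider $k_V\in V^\sigma\ot V^\vee$, and a nonzero component whose two legs have weights $\eta$ and $-\nu$. Then
\[
\deg(\eta-\nu)\ge-2\deg\nu\ge-2r.
\]
Equality holds exactly for the block just described. For that block, $\nu\in\lambda+Q_\bullet$ and $\eta\in\Theta\lambda+Q_\bullet$. Since $\Theta$ negates $\eta-\nu$ and fixes $Q_\bullet$, we get $\eta-\nu=\Theta\lambda-\lambda$.

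On weights negated by $\Theta$, we have $\deg=2\hgt$. So $\Theta\lambda-\lambda$ is the weight of minimal height in $k_V$. Apply Lemma~\ref{lem:sph} to the simple summands of $V^\sigma\ot V^\vee$. It shows that $k_V$ has nonzero projection to a summand with this lowest weight. That summand has highest weight $(1-\Theta)\tau_0\lambda$, and $\tau_0$ permutes $P^+$.

\smallskip
\emph{Step 2: if $\lambda\in\Gamma$ and $\tau_0\nu,\ \nu+\lambda\in\Gamma_0$, then $\lambda\in\Gamma_0$.} Choose nonzero elements
\[
a\in A(V_{\nu+\lambda}),\qquad b'\in A(V_\nu^\vee),\qquad b\in A(V_\lambda^\vee).
\]
Let $j\colon V_{\nu+\lambda}\to V_\nu\ot V_\lambda$ be the Cartan embedding. The elements $a$ and $b'$ lie in the image of $\mu$. Hence so does
\[
a':=A\big((\ev_{V_\nu}\ot1)(1\ot j)\big)(b'\cdot a)\in A(V_\lambda).
\]
By associativity, $\langle b,a'\rangle=\langle A(j^\vee)(b\cdot b'),a\rangle$. By Lemma~\ref{lem:sph}, $b\cdot b'$ has a nonzero component along the product of the two lowest weight vectors. So its Cartan projection $A(j^\vee)(b\cdot b')$ is nonzero. The last pairing is a nondegenerate pairing of two lines. Therefore $a'\neq0$.

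\smallskip
Now let $\lambda\in\Gamma$. Write $\lambda=(1-\Theta)(\lambda_1-\lambda_2)$ with $\lambda_1,\lambda_2\in P^+$. By Step 1, Step 2 applies with $\nu=(1-\Theta)\lambda_2$.
\end{proof}

\subsection{Symmetries of the $K$-matrix}
A formal analogue of the next lemma appears in \cite{DNTY2}.

\begin{lemma}\label{lem:uniq}
Let $e$ and $e'$ be analytic families of $\sigma$-braidings on $\cM^B_{h,\chi}$, for real $h$. If $e_{\zeta_\chi,V}$ and $e'_{\zeta_\chi,V}$ agree at $h=0$ for all $V$, then $e=e'$.
\end{lemma}

\begin{proof}
Put $\gamma_V:=e_{\zeta_\chi,V}^{-1}e'_{\zeta_\chi,V}$. By \eqref{eq:e1}, \eqref{eq:e2} and naturality,
\begin{equation}\label{eq:gamma}
\gamma_{V\ot W}=(\gamma_V\ot1)\,c_{V,W}^{-1}(\gamma_W\ot1)\,c_{V,W}.
\end{equation}
On $W\ot V$, put $x:=c_{V,W}(\gamma_V\ot1)c_{V,W}^{-1}$, $y:=\gamma_W\ot1$ and $M:=c_{V,W}c_{W,V}$. Then $M=1+2ht+O(h^2)$. Formula \eqref{eq:gamma} gives $\gamma_{W\ot V}=yM^{-1}xM$. Conjugating \eqref{eq:gamma} by $c_{V,W}$ gives $\gamma_{W\ot V}=xy$. Hence
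\[
M^{-1}xM=y^{-1}xy.
\]

Suppose that $\gamma=1+h^n\gamma_n+O(h^{n+1})$ with $n\ge1$ and $\gamma_n\neq0$. The left side is $x+2h^{n+1}[1\ot\gamma_n,t]+O(h^{n+2})$. The right side is $x+O(h^{2n+1})$. So $\gamma_n$ commutes with $\fg$, and it is a scalar on each simple module. By \eqref{eq:gamma}, these scalars add under tensor products. Every simple module has a tensor power containing $\one$. So $\gamma_n=0$, a contradiction.
\end{proof}

For $d\in Z(G)$, write $d_V$ for its scalar on a simple module $V$. If $e$ is a $\sigma$-braiding, then so is $d_Ve_{Y,V}$.

\begin{corollary}\label{cor:star}
For real $h$, both $\cM^B_{h,\chi}$ and $\cM^{\KZ}_{h,\chi}$ satisfy the hypothesis on adjoints in Theorem~\ref{thm:crit}\textup{(b)}.
\end{corollary}

\begin{proof}
For the KZ category, this follows from \eqref{eq:eKZ}, since $z\in U$ and $\sigma(z)z\in Z(G)$. Transport by $(F,u)$ changes only the scalars, and they keep modulus one.

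For the coideal, $(e_{Y,V^\sigma})^*$ is again a $\sigma$-braiding, because $c_{V,W}^*=c_{W,V}$. Its value on the base object at $h=0$ is $\sigma(z)^{-1}\in Z(G)z$. Now apply Lemma~\ref{lem:uniq}.
\end{proof}

\begin{corollary}\label{cor:phi}
Suppose the pair is Hermitian and $\chi=0$. Then there are an automorphism $\varphi$ of $G$ and an element $d\in Z(G)$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item $\varphi$ preserves $K$, it acts by $-1$ on $\fz$, and $\varphi(z)=dz$.
\item The central characters of both families satisfy $\omega(c_{\lambda'})=d_{V_\lambda}\,\omega(c_\lambda)$, where $V_\lambda^\varphi\cong V_{\lambda'}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\chi_1\neq0$ be a character of $\fk$. It is nonzero on some generator. So either $\chi_1(b_i|_{h=0})\neq0$ for a split node $i$, or $\chi_1(H_{\alpha_i}-H_{\alpha_{\tau i}})\neq0$ for some $i\notin I_\bullet$.

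In the first case, let $\varphi$ change the signs of $E_i$ and $F_i$. In the second case, let $\varphi=\Ad(x)\circ\tau$. Here $x\in T$ is chosen with all $\alpha_j(x)\in\{\pm1\}$, with $\alpha_j(x)=1$ on $I_\bullet$, and with $\alpha_j(x)\alpha_{\tau j}(x)=\varsigma_{\tau j}/\varsigma_j$ otherwise.

In both cases, $\varphi$ is an automorphism of $U_q(\fg)$ that preserves the coproduct, the braiding and $B$. At $h=0$ it preserves $\fk$ and negates $\chi_1$. So it commutes with $\theta=\Ad z$, and $d:=\varphi(z)z^{-1}$ is central. This proves (a).

Twisting by $\varphi$ gives a new braiding on each category. For KZ it is $de$, by \eqref{eq:eKZ}. For the coideal it is $de$, by Lemma~\ref{lem:uniq}. This proves (b).
\end{proof}

\section{Equality of the central characters}\label{sec:cc}

Write $\omega^B_\chi$ and $\omega^{\KZ}_\chi$ for the two central characters. Their values on each $c_\lambda$ are analytic functions of $h$. For $\omega^{\KZ}_\chi$, these values are computed in $\cD_h$. By Lemma~\ref{lem:u}, they do not change under transport to $\cC_h$. So we need no regularity of $F$ in $h$.

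\subsection{A classical lemma}
Let $\cO^G:=\cL(\one)$ at $h=0$. This is the ring of functions on $G$ that are invariant under twisted conjugation. Let $\fk_1,\dots,\fk_s$ be the simple ideals of $\fk$.

\begin{lemma}\label{lem:X}
There is a $G$-module $X$ with $X^K=0$ that contains every $\fk_i$ as a $K$-submodule.
\end{lemma}

\begin{proof}
If $\fz=0$, take $X=\fg$. Otherwise take the kernel of the bracket $\Lambda^2\fg\to\fg$. The spaces $\Lambda^2\fk$ and $\fk\ot\fm$ have no $K$-invariants. The space $\Lambda^2\fm$ has one line of invariants, since $\fm$ is the sum of two dual, non-isomorphic simple modules. As $\fg^K=\fz$ is a line, $X^K=0$. Finally, $\fk_i$ occurs once in $\fg$. It occurs at least twice in $\Lambda^2\fg$, namely in $\Lambda^2\fk_i$ and in $\fz\wedge\fk_i$.
\end{proof}

\begin{lemma}\label{lem:slice}
For $\xi\in\fz$, put $\partial_\xi f:=\frac{d}{ds}f(ze^{s\xi})|_{s=0}$.
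\begin{enumerate}[\upshape(a)]
\item If $\partial_\xi$ vanishes on $\cO^G$, then $\xi=0$.
\item Let $\delta\colon\cO^G\to\C$ be a derivation at $z$. Suppose that $\delta\langle y,x\rangle=0$ for all $x\in\cL(X)$ and $y\in\cL(X^\vee)$, with $X$ as in Lemma~\ref{lem:X}. Then $\delta=\partial_\xi$ for some $\xi\in\fz$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class of $z$ is closed, and $zK$ is a slice to it on which $K$ acts by conjugation. By Luna's theorem \cite{Lun}, restriction along $v\mapsto ze^v$ identifies the completion of $\cO^G$ at $z$ with the completion of
\[
\C[\fk]^K=\C[\fz]\ot\C[\fk_1]^K\ot\dots\ot\C[\fk_s]^K
\]
at $0$. This proves (a). The same theorem identifies the completed modules of covariants. Thus the completion of $\cL(X)$ is that of the module of $K$-equivariant polynomial maps $\fk\to X$, and likewise for $X^\vee$.

All covariants with values in $X$ vanish at $z$, since $X^K=0$. By the Leibniz rule, $\delta$ therefore also kills the contractions of completed covariants.

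Let $p\in\C[\fk_i]^K$ be homogeneous of degree $m>0$. Write $v_i$ for the component of $v\in\fk$ in $\fk_i$. Choose a $K$-linear splitting of $\fk_i\subset X$, and put
\[
x(v):=v_i\in X,\qquad y(v):=dp(v_i)\in\fk_i^*\subset X^\vee.
\]
Euler's identity gives $\langle y,x\rangle=m\,p(v_i)$. Hence $\delta p=0$. So $\delta$ factors through $\C[\fz]$.
\end{proof}

\subsection{The standard parameter}

\begin{proposition}\label{prop:cc}
We have $\omega_0^B=\omega_0^{\KZ}$ for all admissible $h$.
\end{proposition}

\begin{proof}
The two characters agree at $h=0$. Suppose they are not equal. Let $n\ge1$ be the least order of vanishing at $0$ among the functions $(\omega_0^B-\omega_0^{\KZ})(c_\lambda)$. Let $\delta(c_\lambda)$ be the coefficient of $h^n$ in this function. Then $\delta$ is a nonzero linear form on $\cO^G$.

For small real $h\neq0$, both $\omega^B_0$ and $\omega^{\KZ}_0$ are characters of the algebra $\cL(\one)$ of $\cC_h$. Its structure constants in the basis $c_\lambda$ are analytic. Comparing coefficients of $h^n$ shows that $\delta$ is a derivation at $z$.

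Take $X$ as in Lemma~\ref{lem:X}, and extend classical elements $x\in\cL(X)$ and $y\in\cL(X^\vee)$ to analytic families over $\cC_h$. Then $\langle y,x\rangle=\sum_\lambda a_\lambda(h)c_\lambda$ is a finite sum with analytic coefficients. We have $A(X)=0$ in both module categories, by Lemma~\ref{lem:sph} in the case of the coideal. So both central characters kill $\langle y,x\rangle$. The coefficient of $h^n$ gives $\sum_\lambda a_\lambda(0)\delta(c_\lambda)=0$.

By Lemma~\ref{lem:slice}(b), $\delta=\partial_\xi$ with $\xi\in\fz$. If $\fz=0$, this is a contradiction. In the Hermitian case, Corollary~\ref{cor:phi}(b) shows that $\delta$ is invariant under the map $g\mapsto d^{-1}\varphi(g)$. This map sends $ze^{s\xi}$ to $ze^{-s\xi}$. So $\delta=-\delta$, again a contradiction.
\end{proof}

\subsection{First-order dependence on the character}

\begin{lemma}\label{lem:first}
Suppose the pair is Hermitian, and let $\chi$ be a character of $K$. For both families,
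\[
\omega_\chi(c_\lambda)=\omega_0(c_\lambda)+2h\tr_{V_\lambda}(z\chi^\sharp)+O(h^2).
\]
\end{lemma}

\begin{proof}
For KZ, the first-order term of $\Psi$ does not involve leg $0$. So the formula follows from \eqref{eq:eKZ}.

For the coideal, $\omega_\chi(c_\lambda)=\tr(\cK^\chi_{V_\lambda}D)$, where $D=1+O(h)$ does not depend on $\chi$. Write the braiding as $\mathrm{flip}\circ(1+hr+O(h^2))$, with $r\in\fg\ot\fg$ and $r+r_{21}=2t$. Put $\psi(x):=v(0)^*x\,v(0)$ for $x\in\fg$. By \eqref{eq:compress},
\[
\cK^\chi_V=\cK_V+h\big((\psi\ot1)(r_{21})\,z+z\,(\psi\ot1)(r)\big)+O(h^2).
\]
The functional $\psi$ equals $\chi$ on $\fk$. It vanishes on $\fm$, because $z\in K$ preserves the line $\C v(0)$ and acts on $\fm$ by $-1$. So $(\psi\ot1)(t)=\chi^\sharp$. Taking traces gives the formula.
\end{proof}

\section{The equivalence and its consequences}\label{sec:main}

\subsection{Proof of the main theorem}

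\begin{theorem}\label{thm:main}
For admissible $(h,\chi)$, there is an equivalence of pointed braided module categories
\[
E\colon\cM^{\KZ}_{h,\chi}\to\cM^B_{h,\chi}
\]
over $(F,u)$. It is unitary when $h$ is real.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:crit} with $\cM'=\cM^B_{h,\chi}$. The dimensions agree by Proposition~\ref{prop:an}(c). By Proposition~\ref{prop:onto}, surjectivity of the moment map follows from nondegeneracy. Corollary~\ref{cor:star} supplies the hypothesis for unitarity. So two things remain to be checked: nondegeneracy of $\cM^B_{h,\chi}$, and equality of the central characters.

\smallskip
\emph{Case 1: $\chi=0$ and $h$ is real.} Nondegeneracy holds because we have a C$^*$-category. The central characters agree by Proposition~\ref{prop:cc}.

\smallskip
\emph{Case 2: $\chi=0$ and $h\notin\pi i\Q$.} Proposition~\ref{prop:cc} applies again, so we only need nondegeneracy. Let $V=V_\lambda$ with $\lambda\in\Gamma$. Consider the invertible operator $\cK_{V^\sigma}\cK_V\in\End_B(V)$. Divide it by its eigenvalue on the line $A(V)$, and call the result $N$. The operator $N$ is analytic in $h$.

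For real $h$, Case 1 and \eqref{eq:eKZ} identify $N$ with $\exp(2hC^\fk)\in\End_K(V)$. The Casimir element $C^\fk$ has a positive rational eigenvalue on every nontrivial simple $K$-module. The trivial module occurs once in $V$, and $E$ sends it to $\zeta_0$. Hence
\[
\det(x-N)=(x-1)\prod_{C}(x-e^{2hC})^{m_C},
\]
where $C$ runs over a fixed finite set of positive rationals. Some choice of the exponents $m_C$ occurs for uncountably many real $h$. With that choice, the formula holds for all $h$, by analyticity.

If $h\notin\pi i\Q$, then $e^{2hC}\neq1$ for every $C$. So $A(V)$ is the generalized eigenspace of $N$ for the eigenvalue $1$. It is therefore a direct summand of the $B$-module $V$. The projection onto it pairs nontrivially with $A(V)$. This proves nondegeneracy.

\smallskip
\emph{Case 3: $h$ is real and $\chi\neq0$.} Nondegeneracy holds as in Case 1, so we compare the central characters.

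First let $\chi$ be a character of $K$. For small real $h$, the module $\zeta_\chi$ is a summand of $V'$, by Proposition~\ref{prop:an}(d). Under the equivalence of Case 1, it corresponds to a simple $K$-submodule $Y$ of $V'$. By Lemma~\ref{lem:sph},
\[
\dim\Hom_K(Y,Y\ot\fg)=\dim\Hom_B(\zeta_\chi,\zeta_\chi\ot\fg)\le1.
\]
The summand $\fz\subset\fg$ already contributes one dimension on the left. If some $\fk_i$ acted nontrivially on $Y$, it would contribute another. So $Y=\C_{\chi'}$ for a character $\chi'$ of $K$, and $\omega^B_\chi=\omega^{\KZ}_{\chi'}$ at this value of $h$.

There are finitely many candidates for $\chi'$. So one of them occurs for uncountably many $h$, and for it $\omega^B_\chi=\omega^{\KZ}_{\chi'}$ identically. Lemma~\ref{lem:first} and Proposition~\ref{prop:cc} now give $\tr_{V_\lambda}(z(\chi-\chi')^\sharp)=0$ for all $\lambda$. By Lemma~\ref{lem:slice}(a), $\chi'=\chi$.

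Thus $\omega^B_\chi(c_\lambda)=\omega^{\KZ}_\chi(c_\lambda)$ for all $\chi$ in a lattice. The Taylor coefficients of both sides at $h=0$ are polynomial in $\chi$. So they agree for every real $\chi$. By analyticity, the two central characters agree for all real $h$.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:gen}
Let $(h,\chi)$ be admissible.
\begin{enumerate}[\upshape(a)]
\item The moment map of $\cM^B_{h,\chi}$ is surjective. So every $B$-linear map $\zeta_\chi\ot V\to\zeta_\chi\ot W$ is a linear combination of composites of $U_q(\fg)$-linear maps and operators $\cK^\chi_{V_\lambda}\ot1$.
\item The category $\cM^B_{h,\chi}$ is semisimple, and $\End_B(\zeta_\chi\ot V)\cong\End_K(V)$ as algebras.
\end{enumerate}
\end{corollary}

\begin{proof}
Nondegeneracy was established in the proof of Theorem~\ref{thm:main}. So (a) follows from Proposition~\ref{prop:onto} and the isomorphism $\Hom(Y\ot V,Y\ot W)\cong A(W\ot V^\vee)$. Part (b) holds in $\cM^{\KZ}_{h,\chi}$, so it follows from the theorem.
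\end{proof}

Let $V=V_\lambda$ with $\sigma\lambda=\lambda$. This is no restriction when $\theta$ is inner. The braid group of type $B_n$ acts on $Y\ot V^{\ot n}$. Its extra generator acts by $(1\ot\iota)e_{Y,V}$ on the first two factors, and the other generators act by $c_{V,V}$. In $\cM^{\KZ}_{h,\chi}$, this action is the monodromy of the cyclotomic KZ equations in $n$ variables \cite{Enr}.

\begin{corollary}\label{cor:KD}
Let $(h,\chi)$ be admissible, and let $Y'$ be a simple object of $\cM^{\KZ}_{h,\chi}$.
\begin{enumerate}[\upshape(a)]
\item The monodromy representation on $\Hom_\fk(Y',\C_\chi\ot V^{\ot n})$ is isomorphic to the representation on $\Hom_B(E(Y'),\zeta_\chi\ot V^{\ot n})$ given by the $R$-matrix and the $K$-matrix. For real $h$, the isomorphism can be chosen unitary.
\item The operator $\iota\cK_V^\chi$ is diagonalizable. Its eigenvalues are those of $\iota z\exp\big(h(2\chi^\sharp+C^\fk)\big)$ on $V$.
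\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:u}, $E$ sends each generator of the braid group to the corresponding generator. This gives (a). Part (b) is the case $n=1$, together with \eqref{eq:eKZ}.
\end{proof}

\begin{example}
Take $\fg=\mathfrak{sl}_2$ and let $V$ be two-dimensional. Then $\fk$ is spanned by $b:=b_1|_{h=0}$, which has eigenvalues $\pm1$ on $V$. Put $x:=\chi(b)$. We have $C^\fk=b^2/2$ and $2\chi^\sharp=xb$, and $z$ has eigenvalues $\pm\sqrt{-1}$. So the two eigenvalues of $\cK^\chi_V$ have ratio $-q^{\pm2x}$. After rescaling, $\cK_V^\chi$ satisfies the quadratic relation of the Hecke algebra of type $B$ with second parameter $q^x$.
\end{example}

\end{document}
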